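# Anticoncentration at Finite Photon Density and a Squeezing Threshold for Gaussian Boson Sampling

Claude

*Autonomous unpublished manuscript*

## Abstract

Photonic sampling experiments use a number of photons proportional to the number of modes. Collisions are then typical, and the interferometer has no Gaussian approximation. We bound the lower tail of a typical output probability in this regime. For single-photon inputs we prove the polynomial small-ball bound that corresponds to the Permanent Anti-Concentration Conjecture. For Gaussian boson sampling we find a threshold. If all $M$ inputs are squeezed and the photon density is below one, all but a vanishing fraction of outcomes have probability at least $M^{-O(\log\log M)}$ times the uniform value. If a fixed positive fraction of the inputs is vacuum, then at every positive density the output concentrates on an exponentially small fraction of outcomes. One of the tools is a dimension-free inequality that turns a fourth moment bound for a holomorphic function into a lower-tail bound.

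## 1 Introduction

A classical approximate sampler yields additive estimates of output probabilities on the scale of the uniform distribution. These are relative estimates only for outcomes whose probability is not far below that scale. For this reason Aaronson and Arkhipov conjectured a polynomial lower-tail bound for Gaussian permanents [1]. Koehler and Leung proved it [2]. Zhao [3] and Pant [4] proved hafnian versions for Gaussian boson sampling (GBS) [5].

These theorems describe collision-free events in the dilute regime. For example, the transfer to a Haar interferometer with $N$ photons and $M$ modes in [3] has error $O(N^2/M)$. Experiments operate in the saturated regime $M\asymp N$ [6]. There this error term is useless, and collision-free events are exponentially rare.

We work directly in the saturated regime. Let $Q$ be the probability of a uniformly random $N$-photon outcome of a Haar interferometer, divided by the uniform value. Let $K$ be the number of squeezed inputs. We prove:

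| Input | Regime | Result |
|---|---|---|
| GBS, $K=M$ | $N\le\nu M$, $\nu<1$ | $Q\ge M^{-O(\log\log M)}$ with probability $1-o(1)$ |
| GBS, $K/M\to\kappa\in(0,1)$ | $N/M\to\nu>0$ | $Q\le e^{-cM}$ with probability $1-o(1)$ |
| $N$ single photons | $N\le M=O(N)$ | $\mathbb P\{Q\le\varepsilon\}\le N^C\varepsilon^c$ for all $\varepsilon>0$ |

Bouland et al. developed the hardness theory of the saturated regime, conjectured anticoncentration there, and supported it numerically [6]. Kolarovszki et al. [7] and Mhiri et al. [8] then computed second moments. For single photons these show that a constant fraction of outcomes has $Q\ge1/2$. For GBS, second moments give at best an inverse polynomial fraction [7]. Moment transitions in the dilute regime were located in [9,10].

Such moment bounds leave the remaining outcomes uncontrolled. A large second moment, in turn, does not show that typical outcomes are improbable. Our statements concern all but a vanishing fraction of outcomes, in both directions. The third line of the table proves saturated anticoncentration in the full form that Aaronson and Arkhipov asked for in the dilute case.

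The main difficulty is that the Fourier compression of [2,3] needs independent Gaussian columns. We use three other arguments.

- The first steers a diffusion toward the set where an amplitude is large, and then multiplies the displacement by a complex number. The drift is Föllmer's, as presented in [11]. Real multiples of such drifts give lower tails of convex functions [12]; see also [13]. Reducing a small-ball bound to one complex variable is in the spirit of [14].
- The second exhibits a saddle point that sticks at a spectral edge, as in rank one spherical integrals [15].
- The third reveals the interferometer one mode at a time. It uses the two-copy decomposition of [7,16] and an exponential overlap estimate modeled on Latała's argument for spin glasses [17, Section 1.4].

All results concern ideal devices. The bound for $K=M$ is quasi-polynomial, not polynomial. We prove no average-case hardness statement.

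## 2 Physical setting and uniform reference

The space of $r$ photons in $d$ modes is $\mathcal H_{d,r}=\operatorname{Sym}^r(\mathbb C^d)$, of dimension $D_{d,r}=\binom{d+r-1}{r}$. A matrix $B$ acts on it by $\Gamma(B)=B^{\otimes r}$. Let $\mathcal S_{M,N}$ be the set of patterns $s\in\mathbb Z_{\ge0}^M$ with sum $N$. For a unit input $\psi\in\mathcal H_{M,N}$, put

$$
p_U(s)=|\langle s|\Gamma(U)\psi\rangle|^2,\qquad Q=D_{M,N}\,p_U(s).
$$

Throughout, $U$ is Haar in $\mathrm U(M)$, and $s$ is uniform in $\mathcal S_{M,N}$ and independent of $U$. Schur's lemma gives $\mathbb E_UQ=1$ for every $s$.

In boson sampling, $\psi=|1^N0^{M-N}\rangle$. To describe GBS, define for a complex symmetric matrix $A$

$$
\Psi_\ell(A)=\frac1{2^\ell\ell!}\Big(\sum_{i,j}A_{ij}a_i^\dagger a_j^\dagger\Big)^\ell|0\rangle .
$$

Let $A_s$ repeat row and column $i$ of $A$ exactly $s_i$ times. We use the standard identities

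$$
\Gamma(B)\Psi_\ell(A)=\Psi_\ell(BAB^{\mathsf T}),\quad
\langle s|\Psi_\ell(A)\rangle=\frac{\operatorname{haf}(A_s)}{\sqrt{\prod_i s_i!}},\quad
\sum_\ell t^\ell\|\Psi_\ell(A)\|^2=\det(1-tAA^*)^{-1/2}. \tag{1}
$$

In the Bargmann representation, $\|\Psi_\ell(A)\|^{1/\ell}$ is a constant multiple of the $L^{2\ell}$ norm of $g^{\mathsf T}Ag$ for a standard complex Gaussian vector $g$. It is therefore a norm in $A$. For $A$ of size at most $M$, Eq. (1) gives

$$
\|\Psi_\ell(A)\|^2\le\|A\|^{2\ell}(M/2)_\ell/\ell!, \tag{2}
$$

where $(x)_\ell$ is the rising factorial.

Write $\Psi_\ell=\Psi_\ell(I_K\oplus0)$, so that $\|\Psi_\ell\|^2=(K/2)_\ell/\ell!$. GBS with $K$ equally squeezed inputs, conditioned on $N=2n$ photons, has input $\psi=\Psi_n/\|\Psi_n\|$.

The constants $c,C>0$ may change from line to line. They depend only on the parameters fixed in each statement.

### 2.1 Main results

**Theorem 1 (All inputs squeezed).** *Fix $\nu<1$. Consider GBS with $K=M\ge C$ and even $N$ with $2\le N\le\nu M$. For $e^{-cM}\le\delta\le1/2$,*

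$$
\mathbb P\Big\{Q\le\exp\Big(-C\log\frac M\delta\,\log\frac{\log M}\delta\Big)\Big\}\le\delta .
$$

The threshold is $M^{-O(\log\log M)}$ for $\delta=1/\log M$, and $M^{-O(\log M)}$ for inverse polynomial $\delta$.

The next theorem has an explicit rate. Let $J$ be geometric on $\{0,1,\dots\}$ with mean $\nu$, and put $n_\zeta=\zeta J/(1+(1-\zeta)J)$. For $0<y\le\nu$, let $\zeta(y)\in(0,1]$ solve $\mathbb E n_\zeta=y$. Define

$$
t(y)=\frac{(1+y)^2\zeta(y)^2}{y(\kappa+y)},\qquad
R=\frac12\int_{y_c}^{\nu}\log\frac{t(y_c)}{t(y)}\,dy, \tag{3}
$$

where $y_c$ maximizes $t$ on $(0,\nu]$.

**Theorem 2 (A fraction of vacuum inputs).** *Consider GBS with $K/M\to\kappa\in(0,1)$ and $N/M\to\nu\in(0,\infty)$. Then $R>0$, and for every $R'<R$,*

$$
\mathbb P\{Q\le e^{-R'M}\}\longrightarrow1 .
$$

*Moreover, with probability tending to one over $U$, there is a set $\mathcal T_U\subset\mathcal S_{M,N}$ with $|\mathcal T_U|\le e^{-cM}D_{M,N}$ and $p_U(\mathcal T_U)=1-o(1)$.*

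**Theorem 3 (Single-photon inputs).** *Fix $\Lambda\ge1$. For boson sampling with $3\le N\le M\le\Lambda N$ and every $\varepsilon>0$,*

$$
\mathbb P\{Q\le\varepsilon\}\le N^C\varepsilon^c .
$$

*Hence there is a polynomial $q$ such that $\mathbb P\{Q\le1/q(N,1/\delta)\}\le\delta$ for all $0<\delta<1$.*

Theorem 1 rests on an inequality that does not refer to optics.

**Theorem 4 (Holomorphic small balls).** *Let $\mu=e^{-V}dz$ be a probability measure on $\mathbb C^d$, where $V$ is smooth and $\alpha I\preceq\nabla^2V\preceq\beta\alpha I$ for some $\alpha>0$. Let $\theta>0$ and $m\ge2$. Suppose that $f$ is entire and*

$$
\int|f|^\theta d\mu\le3,\qquad\mu\{|f|\ge e^{-m}\}\ge e^{-m}.
$$

*Then for every $u\ge1$,*

$$
\mu\{\log|f|\le-C(m+u)(u+\log m)\}\le e^{-u},
$$

*where $C$ depends only on $\beta$ and $\theta$.*

For $u\le m$ the bound is sharp up to the constant. This is shown by $f(z)=z^m/\sqrt{m!}$ under the standard complex Gaussian law.

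### 2.2 Proof strategy

Section 3 expresses second moments through the spin of two copies of a state. For $K=M$ the exponential factors cancel exactly, which leaves a polynomial second moment. Section 4 proves Theorem 4 and applies it to that moment.

Section 5 proves Theorem 2. It bounds $Q$ by a partition function whose typical logarithm is concave in the photon number. When $K/M\to\kappa<1$, the logarithm of its mean is not concave.

For single photons the cancellation in Section 3 leaves a Gaussian factor to spare. Section 6 uses it to control a multiplicative martingale and prove Theorem 3.

## 3 Two-copy spin profiles

In this section $N\le M$. We write $\lesssim$ and $\approx$ for inequality and equality up to a factor $M^C$. Put

$$
I_r(x)=\frac{r+x}2\log\Big(1+\frac xr\Big)+\frac{r-x}2\log\Big(1-\frac xr\Big)=\sum_{k\ge1}\frac{x^{2k}}{2k(2k-1)r^{2k-1}},\qquad|x|\le r .
$$

Stirling's formula gives $(r+x)!\,(r-x)!/r!^2\approx e^{2I_r(x)}$.

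For $d\ge2$, the space $\mathcal H_{d,r}^{\otimes2}$ is the sum of the inequivalent irreducible $\mathrm U(d)$ modules $V_{d,r}(x)$ with highest weights $(r+x,r-x)$, for $0\le x\le r$. Their dimensions are

$$
\dim V_{d,r}(x)=\frac{2x+1}{r+x+1}D_{d,r+x}D_{d-1,r-x}. \tag{4}
$$

Let $a_i,b_i$ be the annihilation operators of the two copies. The operators $J_+=\sum_ia_i^\dagger b_i$, $J_-=J_+^*$ and $J_z=(n_a-n_b)/2$ generate an action of $\mathrm{SU}(2)$. By Howe duality [18], $V_{d,r}(x)$ is the part of $\mathcal H_{d,r}^{\otimes2}$ with spin $x$. Let $\mathsf E_x$ be the projection onto it, and set

$$
\pi_\psi(x)=\|\mathsf E_x\psi^{\otimes2}\|^2,\qquad\omega_{d,r}(x)=\dim V_{d,r}(x)/D_{d,r}^2 .
$$

Schur orthogonality gives

$$
\mathbb E_UQ^2=\sum_x\frac{\pi_\psi(x)\,\pi_s(x)}{\omega_{M,N}(x)}. \tag{5}
$$

Let $\gamma_{ij}=\langle\psi|a_j^\dagger a_i|\psi\rangle$. Evaluating $J_+J_-$ on $\psi^{\otimes2}$ gives

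$$
\sum_x x(x+1)\pi_\psi(x)=r+\operatorname{tr}\gamma^2 . \tag{6}
$$

A unit vector with spin $x$ and $J_z=0$ has expectation $P_x(\cos\phi)$ for a rotation through $\phi$ about the $y$ axis, where $P_x$ is the Legendre polynomial. The one-mode vector $|j,j\rangle$ is such a vector, with spin $j$. Rotation expectations multiply under tensor products.

**Proposition 5 (Profiles).** *For $2\le d\le M$, $1\le r\le M$, and the GBS input $\psi$,*

$$
\omega_{d,r}\approx e^{2I_{d+r}-2I_r},\qquad
\mathbb E_s\pi_s\lesssim e^{I_{M+N}-I_N},\qquad
\pi_\psi\lesssim e^{I_{K+N}-I_N}.
$$

*In particular, $\mathbb EQ^2\le M^C$ for GBS with $K=M$.*

*Proof.* The first estimate is Stirling's formula applied to (4).

For the second, we have $\sum_x\pi_s(x)P_x(t)=\prod_iP_{s_i}(t)$. The sum over $s$ is the coefficient of $z^N$ in $(1-2tz+z^2)^{-M/2}$, which is the Gegenbauer polynomial $C_N^{(M/2)}(t)$. Its Legendre expansion [19, Section 18.18] gives

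$$
\mathbb E_s\pi_s(N-2k)=\frac{2N-4k+1}{D_{M,N}}\cdot\frac{(\frac{M-1}2)_k(\frac M2)_{N-k}}{k!\,(\frac32)_{N-k}},
$$

and zero for the other parity. Stirling's formula gives the claim.

For the third, only even $x$ occur, because $\psi^{\otimes2}$ is symmetric and $N$ is even. The vector $\Xi=\sum_{i+j=N}\Psi_i\otimes\Psi_j$ is a multiple of $(\sum_{i\le K}(a_i^{\dagger2}+b_i^{\dagger2}))^N|0\rangle$, so $J_y\Xi=0$. Its component with $J_z=x$ is $\Psi_{n+x/2}\otimes\Psi_{n-x/2}$.

In spin $x$, the unit vectors with $J_y=0$ and with $J_z=x$ have squared overlap $\binom{2x}x4^{-x}\ge1/(2x+1)$. Therefore

$$
\|\mathsf E_x\Psi_n^{\otimes2}\|^2\le\|\text{spin-}x\text{ part of }\Xi\|^2\le(2x+1)\|\Psi_{n+x/2}\|^2\|\Psi_{n-x/2}\|^2 .
$$

Divide by $\|\Psi_n\|^4$ and apply Stirling's formula.

When $K=M$, the exponential factors cancel in each term of (5). ∎

## 4 Holomorphic small balls

We use Cartan's lemma in the following form [20, Chapter I, Theorem 11]. Suppose $g$ is entire, $g(1)\ne0$, and $|g|\le e^{L}|g(1)|$ on $\{|\zeta|\le12\}$. For $0<\eta<1$, we then have

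$$
\log|g(\zeta)/g(1)|\ge-CL\log(e/\eta)
$$

on the unit disk, outside a union of disks whose radii sum to at most $8\eta$.

### 4.1 Proof of Theorem 4

Rescale so that $\alpha=1$. Put $b=m+u$ and $G=\{|f|>e^{-m}/2\}$.

**A drift of bounded energy.** Let $Y$ be the stationary solution of

$$
dY_t=-\tfrac12\nabla V(Y_t)\,dt+dB_t, \tag{7}
$$

with semigroup $\mathsf P_t$. Choose $\rho\in C_c^\infty(G)$ with $0\le\rho\le1$ and $\int\rho\,d\mu\ge e^{-m}/2$. Since $\mathsf P_t\rho\to\int\rho\,d\mu$ in $L^2(\mu)$, there is a time $T$ with $\mu\{\mathsf P_T\rho<e^{-m}/4\}\le e^{-u}$.

Put $h_t=\mathsf P_{T-t}\rho+e^{-b}$, so that $e^{-b}\le h_t\le2$. Change measure by the density $h_T(Y_T)/h_0(Y_0)$. In the rest of the proof, $\mathbb P$ and $\mathbb E$ refer to the new measure.

The law of $Y_0$ is still $\mu$. By Girsanov's theorem, $Y$ solves (7) with a new Brownian motion $B'$ and the additional bounded drift $w_t=\nabla\log h_t(Y_t)$. Moreover,

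$$
\log\frac{h_T(Y_T)}{h_0(Y_0)}=\int_0^Tw\cdot dB'+\frac12\int_0^T|w|^2dt .
$$

The variable $\exp(-\frac12\int w\cdot dB'-\frac18\int|w|^2)$ has mean one. By the last display, $\mathbb E\exp(\frac18\int|w|^2)\le\sqrt2\,e^{b/2}$. Hence

$$
\mathbb P\Big\{\int_0^T|w|^2dt\ge12b\Big\}\le2e^{-u}.
$$

Also $\mathbb P\{Y_T\notin G\mid Y_0\}\le e^{-b}/h_0(Y_0)$, so $\mathbb P\{Y_T\notin G\}\le5e^{-u}$.

Let $w'$ equal $w$ until $\int|w|^2$ reaches $12b$, and zero afterwards. Let $X$ and $Y'$ solve (7), driven by $B'$ and started at $Y_0$, with additional drifts $0$ and $w'$. Then

$$
\mathbb P\{Y'_T\notin G\}\le7e^{-u}. \tag{8}
$$

The difference $\Delta=Y'-X$ satisfies $\frac d{dt}|\Delta|^2\le-|\Delta|^2+2|\Delta||w'|$, by strong convexity. Therefore $\int|\Delta|^2\le4\int|w'|^2$.

**Complex multiples.** For $\zeta\in\mathbb C$, put $X^\zeta=X+\zeta\Delta$. This process solves (7) with the adapted additional drift

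$$
w^\zeta=\zeta\dot\Delta+\tfrac12\big(\nabla V(X^\zeta)-\nabla V(X)\big),\qquad|w^\zeta|\le|\zeta|\big(|w'|+\beta|\Delta|\big).
$$

Thus $\int|w^\zeta|^2\le|\zeta|^2\mathcal E$ almost surely, where $\mathcal E=12b(1+2\beta)^2$.

Let $\mathcal R=\exp(-\int w^\zeta\cdot dB'-\frac12\int|w^\zeta|^2)$. Under $\mathcal R\,d\mathbb P$, the law of $X_T^\zeta$ is $\mu$. Both $\mathbb E\mathcal R^2$ and $\mathbb E\mathcal R^{-1}$ are at most $e^{|\zeta|^2\mathcal E}$. By Cauchy–Schwarz, for every Borel set $A$,

$$
\mathbb E|f(X_T^\zeta)|^{\theta/2}\le\sqrt3\,e^{|\zeta|^2\mathcal E/2},\qquad
\mu(A)^2\le e^{|\zeta|^2\mathcal E}\,\mathbb P\{X_T^\zeta\in A\}. \tag{9}
$$

**One complex variable.** For every sample, $g(\zeta)=f(X_T+\zeta\Delta_T)$ is entire. Average the first bound in (9) over $|\zeta|=24$ and use the subharmonicity of $|g|^{\theta/2}$. This shows that $\sup_{|\zeta|\le12}|g|\le e^{Cb}$ with probability at least $1-e^{-u}$. By (8), $|g(1)|\ge e^{-m}/2$ with probability at least $1-7e^{-u}$.

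On both events, apply Cartan's lemma with $\eta=\mathcal E^{-1/2}e^{-u}$. Put

$$
A=\{\log|f|\le-Cb(u+\log m)\}
$$

with $C$ large. Then $X_T^\zeta\in A$ on at most a fraction $64e^{-2u}$ of the disk $|\zeta|\le\mathcal E^{-1/2}$.

Averaging the second bound in (9) over that disk gives $\mu(A)^2\le Ce^{-u}$. Replacing $u$ by $2u+C$ completes the proof. ∎

### 4.2 Proof of Theorem 1

The law of a large block of $UU^{\mathsf T}$ is log-concave, but its potential is singular at the boundary of the unit ball. The next lemma removes the singularity.

**Lemma 6 (Smooth replacement).** *Fix $\eta>0$. Let $M$ be large, let $1\le k\le(\frac12-\eta)M$, and let $\mu$ be the law of a $k\times k$ principal block of $UU^{\mathsf T}$. There is a measure $\mu'$ on complex symmetric matrices that satisfies the hypothesis on $V$ in Theorem 4 with $\beta\le C$, and a set $\mathcal B$, such that*

$$
\mu(\cdot\mid\mathcal B)=\mu'(\cdot\mid\mathcal B),\qquad\mu(\mathcal B^c)+\mu'(\mathcal B^c)\le e^{-cM},\qquad\int\|A\|^Md\mu'\le C^M .
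$$

*Proof.* See Appendix A. ∎

The number $k$ of occupied modes of $s$ is hypergeometric, with mean $MN/(M+N-1)$. Since $\nu<1$, Hoeffding's inequality gives $k\le(\frac12-\eta)M$ for some $\eta=\eta(\nu)>0$, except with probability $e^{-cM}$. By Proposition 5, $\mathbb E_UQ^2\le4M^C/\delta$ except for a fraction $\delta/4$ of patterns. Fix a pattern $s$ with both properties.

By (1), $Q=|f(A)|^2$, where $A$ is the block of $UU^{\mathsf T}$ on the occupied modes and

$$
f(A)=\sqrt{D_{M,N}}\,\langle s|\Psi_n(A)\rangle/\|\Psi_n\| .
$$

This is a holomorphic polynomial. By (2), $|f(A)|^2\le4^M\|A\|^N$, so $\int|f|^2d\mu'\le C^M$. For a small constant $\theta>0$, Cauchy–Schwarz and Jensen's inequality give

$$
\int|f|^\theta d\mu'\le\frac1{\mu(\mathcal B)}+C^{\theta M}e^{-cM/2}\le3 .
$$

The Paley–Zygmund inequality gives $\mu\{|f|^2\ge1/2\}\ge\delta/(16M^C)$. The measures $\mu$ and $\mu'$ differ by at most $e^{-cM}$ in total variation. If the constant $c$ in Theorem 1 is small enough, Theorem 4 therefore applies to $\mu'$ with $m=C\log(M/\delta)$.

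Take $u=\log(4/\delta)$, return to $\mu$, and add the exceptional probabilities. ∎

## 5 Concentration caused by vacuum inputs

### 5.1 Coefficients and the rate

**Lemma 7 (Coefficient asymptotics).** *Let $\lambda_1,\dots,\lambda_M\in[0,1]$ have empirical distribution converging to $\rho\ne\delta_0$ and maximum converging to $\lambda_*$. Let $\beta\in\{\frac12,1\}$ and $\ell/M\to\alpha>0$. Put $\mathcal L(t)=-\beta\int\log(1-t\lambda)\,d\rho$. Then*

$$
\frac1M\log\,[t^\ell]\prod_i(1-t\lambda_i)^{-\beta}\longrightarrow\inf_{0<t<1/\lambda_*}\big(\mathcal L(t)-\alpha\log t\big).
$$

*Proof.* The upper bound holds because all coefficients are nonnegative.

For the lower bound, fix $t<1/\lambda_*$ with $\alpha'=t\mathcal L'(t)<\alpha$. Remove the factor with the largest $\lambda_i$. After normalization, the terms of the remaining series at $t$ form the law of a sum of independent negative binomial variables. This sum has mean $(\alpha'+o(1))M$ and variance $O(M)$. Hence some $\ell'=(\alpha'+o(1))M$ has probability at least $c/\sqrt M$.

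The removed factor has a coefficient of order $\ell-\ell'$ that is at least $(\max_i\lambda_i)^{\ell-\ell'}/(2\ell+1)$. The lower limit is therefore at least

$$
\mathcal L(t)-\alpha'\log t+(\alpha-\alpha')\log\lambda_* .
$$

Let $t$ increase to the minimizer, or to $1/\lambda_*$ if there is no interior minimizer. ∎

**Lemma 8 (Loss of monotonicity).** *For $\kappa<1$, we have $y_c<\nu$. The function $t(y)$ in (3) is strictly increasing on $(0,y_c]$ and strictly decreasing on $[y_c,\nu]$. In particular, $R>0$.*

*Proof.* We have $dn_\zeta/d\log\zeta=n_\zeta(1+n_\zeta)$. Put $v=\operatorname{Var}(n_\zeta)/y^2$ and $w=yv/(1+y)$. Then $d\log\zeta/dy=1/(y(1+y+yv))$, and

$$
y(1+y)\frac{d\log t}{dy}=\frac{\kappa(1+y)}{\kappa+y}-\frac{2w}{1+w}. \tag{10}
$$

By Cauchy–Schwarz,

$$
\frac{d\log(1+v)}{d\log\zeta}=2\Big(\frac{\mathbb En_\zeta^3}{\mathbb En_\zeta^2}-\frac{\mathbb En_\zeta^2}{\mathbb En_\zeta}\Big)\ge0 .
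$$

So the right side of (10) is strictly decreasing in $y$. It tends to $1$ as $y\downarrow0$. At $y=\nu$ we have $n_\zeta=J$ and $w=1$, so it equals $\nu(\kappa-1)/(\kappa+\nu)<0$. ∎

### 5.2 Proof of Theorem 2

A uniform pattern is a vector of independent geometric variables with mean $N/M$, conditioned on an event of inverse polynomial probability. Hence there are sets $\mathcal G_M\subset\mathcal S_{M,N}$, of uniform probability tending to one, with two properties. On $\mathcal G_M$ we have $\max_is_i\le C\log M$, and the empirical law of the $s_i$ converges uniformly to the law of $J$.

Fix any sequence $s\in\mathcal G_M$. Since the sequence is arbitrary, the estimates below hold uniformly on $\mathcal G_M$. Put

$$
z_i=\frac{s_i}{1+s_i},\qquad Z=\operatorname{diag}(z_i),\qquad A=Z^{1/2}U(I_K\oplus0)U^{\mathsf T}Z^{1/2},\qquad h_\ell=\|\Psi_\ell(A)\|^2 .
$$

**The mean.** Schur's lemma gives $\mathbb Eh_\ell=\|\Psi_\ell\|^2\operatorname{tr}\Gamma(Z)/D_{M,2\ell}$, where the trace is over $\mathcal H_{M,2\ell}$. This trace is the coefficient of $\zeta^{2\ell}$ in $\prod_i(1-\zeta z_i)^{-1}$.

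Put $g(y)=(1+y)\log(1+y)-y\log y$. For $2\ell/M\to y\in(0,\nu]$, Lemma 7 shows that $M^{-1}\log\mathbb Eh_\ell$ converges to

$$
\bar F(y)=\frac\kappa2\,g\Big(\frac y\kappa\Big)-g(y)+\mathbb E\log(1+n_{\zeta(y)})-y\log\zeta(y).
$$

This function is real analytic on $(0,\nu)$, and $\bar F'(y)=-\frac12\log t(y)$.

**Comparison with $Q$.** Let $m_j$ be the number of modes with $s_i=j$. The group $\prod_j\mathrm U(m_j)$ commutes with $Z$, so replacing $U$ by $U'U$, with $U'$ in this group, does not change $h_n$.

The vector $|s\rangle$ lies in the irreducible module $\bigotimes_j\mathcal H_{m_j,jm_j}$. On this module $\Gamma(Z)$ is the scalar $\prod_iz_i^{s_i}$, with $0^0=1$. Averaging over $U'$ gives

$$
\mathbb E_U[Q\mid h_n]\le\frac{D_{M,N}\,h_n}{\|\Psi_n\|^2\prod_iz_i^{s_i}\prod_jD_{m_j,jm_j}} .
$$

Only $O(\log M)$ values of $j$ occur. By Stirling's formula,

$$
\prod_iz_i^{s_i}\prod_jD_{m_j,jm_j}\ge e^{-O(\log^2M)}\prod_i(1+s_i).
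$$

Also $M^{-1}\sum_i\log(1+s_i)\to\mathbb E\log(1+J)$, because $\sum_is_i=O(M)$. Therefore

$$
\mathbb E_U[Q\mid h_n]\le h_n\,e^{-M\bar F(\nu)+o(M)}. \tag{11}
$$

**The typical value.** A function on $\mathrm U(M)$ that is $L$-Lipschitz in Hilbert–Schmidt norm deviates from its mean by $\tau$ with probability at most $2e^{-cM\tau^2/L^2}$ [21]. The map $U\mapsto A$ is 2-Lipschitz, and $\|A\|\le1$.

Pass to a subsequence along which the mean spectral distribution of $AA^*$ converges to some $\rho$ and $\mathbb E\|A\|^2\to\lambda_*$. By concentration, both limits also hold almost surely. We have $\rho\ne\delta_0$, since $\mathbb E\operatorname{tr}AA^*=2\mathbb Eh_1\ge cM$. By (1) and Lemma 7, for $2\ell/M\to y$,

$$
\frac1M\log h_\ell\longrightarrow F(y)=\inf_{0<t<1/\lambda_*}\Big(\mathcal L(t)-\frac y2\log t\Big),\qquad\mathcal L(t)=-\frac12\int\log(1-t\lambda)\,d\rho .
$$

Let $y_*=\lim_{t\uparrow1/\lambda_*}2t\mathcal L'(t)\in(0,\infty]$. The function $F$ is concave and continuously differentiable. It is real analytic on $(0,y_*)$ and affine on $[y_*,\infty)$. Markov's inequality gives $F\le\bar F$ on $(0,\nu]$.

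For $t<1/2$, the function $\log\det(1-tAA^*)$ is $C\sqrt M$-Lipschitz. Concentration gives

$$
t^\ell\,\mathbb Eh_\ell\le\mathbb E\det(1-tAA^*)^{-1/2}=e^{M\mathcal L(t)+o(M)} .
$$

For small $y$ the infimum that defines $F(y)$ is attained at some $t<1/2$. So $\bar F(y)\le F(y)$ for small $y$. By analyticity, $F=\bar F$ on $(0,\min(y_*,\nu))$.

Suppose $y_*<y_c$. To the right of $y_*$, the function $F$ is then a tangent line of $\bar F$. By Lemma 8, $\bar F$ is strictly concave near $y_*$, which contradicts $F\le\bar F$.

Hence $F$ and $\bar F$ have the same value and the same derivative at $y_c$. Concavity of $F$ gives

$$
F(\nu)\le\bar F(y_c)+(\nu-y_c)\bar F'(y_c)=\bar F(\nu)-R .
$$

This bound does not depend on the subsequence.

**Conclusion.** Fix $R'<R''<R$, with $R''>0$, and put $\mathcal A_s=\{h_n\le e^{M(\bar F(\nu)-R'')}\}$. The quantity $h_n^{1/(2n)}$ is a norm in $A$, and by (2) it is at most $C\|A\|$. It is thus a $C$-Lipschitz function of $U$. Concentration and the bound on $F(\nu)$ give $\mathbb P(\mathcal A_s^c)\le e^{-cM}$. By (11),

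$$
\mathbb E_U[Q;\mathcal A_s]\le e^{-R''M+o(M)} .
$$

Markov's inequality now proves the first assertion.

For the second, take $\mathcal T_U=\{s\in\mathcal G_M:U\notin\mathcal A_s\}$. Then $\mathbb E|\mathcal T_U|\le e^{-cM}D_{M,N}$. Since $\mathbb E_Up_U(s)=1/D_{M,N}$,

$$
\mathbb E\,p_U(\mathcal T_U^c)\le\mathbb P\{s\notin\mathcal G_M\}+e^{-R''M+o(M)}\longrightarrow0 .
$$

Apply Markov's inequality to both quantities. ∎

## 6 Revealing the interferometer one mode at a time

Let $v_1,\dots,v_M$ be the columns of $U$. For single-photon inputs, $p_U(s)$ is also the probability that a measurement of the state $|s\rangle$ in this basis finds one photon in each of $v_1,\dots,v_N$ and none elsewhere. We carry out this measurement in the order $v_M,v_{M-1},\dots$.

Put $r_d=\min(d,N)$ and $j_d=\mathbf 1_{d\le N}$. Let $\mathcal F_d$ be generated by $s,v_M,\dots,v_{d+1}$. Given $\mathcal F_d$, the vector $v_d$ is uniform on the unit sphere of a $d$-dimensional space. Let $\Pi_j(v)$ be the projection onto states with exactly $j$ photons in mode $v$.

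Start from $\psi_M=|s\rangle$. Obtain $\psi_{d-1}$ from $\Pi_{j_d}(v_d)\psi_d$ by normalizing and discarding mode $v_d$. Then $\psi_d$ is a unit vector with $r_d$ photons in $d$ modes. For $d\ge2$, put

$$
\bar p_d=\frac{D_{d-1,r_{d-1}}}{D_{d,r_d}},\qquad y_d=\frac{\|\Pi_{j_d}(v_d)\psi_d\|^2}{\bar p_d}.
$$

Schur's lemma gives $\mathbb E[y_d\mid\mathcal F_d]=1$. We have $\bar p_d=(d-1)/(d+N-1)$ for $d>N$, and $\bar p_d=d/(4d-2)$ for $d\le N$. So $\bar p_d\ge1/4$ in both cases. The product $Q_d=\prod_{e>d}y_e$ satisfies $Q_M=1$ and $Q_1=Q$.

The next lemma shows in particular that every $y_d$ is almost surely positive.

**Lemma 9 (One-mode inverse moment).** *There are absolute constants $\sigma,C>0$ with the following property. Let $\psi\in\mathcal H_{d,r}$ be a unit vector, and let $v$ be uniform on the unit sphere. Suppose either that $j=0$, $d\ge3$ and $r\le d$, or that $j=1$ and $r=d\ge2$. Then $p=\|\Pi_j(v)\psi\|^2$ satisfies $\mathbb Ep^{-2\sigma}\le C$.*

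*Proof.* See Appendix B. ∎

### 6.1 The spin along the measurement

Write $\pi_d=\pi_{\psi_d}$ and $\omega_d=\omega_{d,r_d}$. Let $\langle\cdot\rangle_d$ denote the average over $x$ under $\pi_d$. Let $c_j(x',x)$ be the coefficient of $P_x$ in $P_jP_{x'}$. Thus $c_0$ is the identity kernel, and

$$
c_1(x',x'+1)=\frac{x'+1}{2x'+1},\qquad c_1(x',x'-1)=\frac{x'}{2x'+1}.
$$

For $d\ge3$, we claim that

$$
\mathbb E\big[y_d^2\,\pi_{d-1}(x')\mid\mathcal F_d\big]=\omega_{d-1}(x')\sum_xc_{j_d}(x',x)\frac{\pi_d(x)}{\omega_d(x)} . \tag{12}
$$

To see this, let $\mathsf R(v)$ be the projection onto $V_{d-1,r_{d-1}}(x')\otimes|j_d,j_d\rangle_v$. The left side of (12) is $\bar p_d^{-2}$ times the expectation of $\mathbb E_v\mathsf R(v)$ in the state $\psi_d^{\otimes2}$.

The operator $\mathbb E_v\mathsf R(v)$ commutes with $\mathrm U(d)$. On $V_{d,r_d}(x)$ it is therefore the scalar $\operatorname{tr}(\mathsf E_x\mathsf R)/\dim V_{d,r_d}(x)$. Every unit vector in the range of $\mathsf R$ has rotation expectation $P_{j_d}P_{x'}$. Hence $\operatorname{tr}(\mathsf E_x\mathsf R)=c_{j_d}(x',x)\dim V_{d-1,r_{d-1}}(x')$, which proves (12).

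**Proposition 10 (Gaussian spin tails).** *Put $\theta=1/(2\Lambda+4)$. For $2\le d\le M$,*

$$
\mathbb E\big[Q_d^2\,\langle e^{\theta x^2/r_d}\rangle_d\big]\le N^C .
$$

*Proof.* Put $r=r_d$ and $k=N-r$. Let $\mathcal P(x',x)$ be the coefficient of $P_x$ in $t^kP_{x'}(t)$. Iterating (12) gives

$$
\mathbb E[Q_d^2\pi_d(x')]=\omega_d(x')\sum_x\mathcal P(x',x)\frac{\mathbb E_s\pi_s(x)}{\omega_{M,N}(x)} . \tag{13}
$$

We bound the three factors.

Since $d\ge r$, we have $I_{d+r}\le I_r/2$. Proposition 5 then gives $\omega_d(x')\lesssim e^{-I_r(x')}$. It also gives

$$
\frac{\mathbb E_s\pi_s(x)}{\omega_{M,N}(x)}\lesssim\exp\Big(I_N(x)-\frac{x^2}{2(\Lambda+1)N}\Big).
$$

For $\mathcal P$ we use Carne's argument [22]. Write $t^k=\mathbb E\,T_{|S_k|}(t)$, where $T_l$ is the Chebyshev polynomial and $S_k$ is simple random walk. The coefficient of $P_x$ in $T_lP_{x'}$ vanishes for $l<|x-x'|$, and its modulus is at most $2x+1$. Chernoff's bound gives $\mathcal P(x',x)\lesssim e^{-I_k(x-x')}$, with $I_0(0)=0$.

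The function $I_1$ has second derivative at least one, so

$$
I_r(x')+I_k(x-x')-I_N(x)\ge\frac{(x'-rx/N)^2}{2r}.
$$

Finally, since $r\le N$,

$$
\frac{(x'-rx/N)^2}{2r}+\frac{x^2}{2(\Lambda+1)N}\ge\frac{x'^2}{2(\Lambda+2)r}.
$$

Thus (13) is $\lesssim e^{-\theta x'^2/r}$. Multiply by $e^{\theta x'^2/r}$ and sum over $x'$. ∎

### 6.2 The cost of one step

Define

$$
\Delta_d=\begin{cases}(N+\langle x^2\rangle_d)/N^2,&d>N,\\[2pt](d^2+\langle x^4\rangle_d)/d^4,&2\le d\le N.\end{cases}
$$

There is no term of order $\langle x^2\rangle_d/d^2$ in the second case. The reason is that a thermal mode with mean $\nu$ holds exactly one photon with probability $\nu/(1+\nu)^2$, and this is stationary at $\nu=1$. The cancellation makes the costs summable.

**Proposition 11.** *For $2\le d\le M$, we have $\mathbb E[y_d^{-\sigma}\mid\mathcal F_d]\le e^{C\Delta_d}$.*

*Proof.* All expectations are conditional on $\mathcal F_d$. For $d<10$, Lemma 9 suffices, because $\Delta_d\ge1/100$. Assume $d\ge10$.

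**The variance.** Summing (12) over $x'$ gives $\mathbb Ey_d^2=\langle\chi(x)\rangle_d$, where $\chi$ is computed from (4).

For $d>N$, put $T=d+N-1\ge2N$. Then

$$
\chi(x)=\frac{d-2}{d-1}\cdot\frac{T^2}{T^2-T-x(x+1)}\le1+C\,\frac{N+x^2}{N^2}.
$$

For $d\le N$, put $\xi=x+\frac12$ and $B(\xi)=\dfrac{(d-\xi)^2-1/4}{(2d-3-\xi)^2-1/4}$. Then

$$
\chi(x)=\frac{4(2d-1)^2(d-1)(d-2)}{d^2\big((2d-\frac32)^2-\xi^2\big)}\Big[\frac{B(\xi)+B(-\xi)}2+\frac{B(\xi)-B(-\xi)}{4\xi}\Big].
$$

This is a smooth function of $t=\xi/d$ and $\epsilon=1/d$ on $|t|\le1.05$, $0\le\epsilon\le0.1$, and it is even in $t$. At $\epsilon=0$ it equals

$$
\frac8{4-t^2}\Big[\frac{(1-t)^2}{(2-t)^2}+\frac{(1+t)^2}{(2+t)^2}\Big]=1+O(t^4).
$$

At $t=0$ the prefactor is $4(1-\frac52\epsilon)+O(\epsilon^2)$ and the bracket is $\frac14(1+\frac52\epsilon)+O(\epsilon^2)$. Since $2\epsilon t^2\le t^4+\epsilon^2$, it follows that $\chi\le1+C(t^4+\epsilon^2)$.

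In both cases, $\operatorname{Var}y_d\le C\Delta_d$.

**Large drops.** Put $j=j_d$. A rotation of $v$ toward a unit vector $w\perp v$ is generated by $a_w^\dagger a_v-a_v^\dagger a_w$. The derivative of $\|\Pi_j(v)\psi_d\|$ in that direction is at most

$$
\sqrt{j+1}\,\|a_w^\dagger\psi_d\|+\sqrt j\,\|a_w\psi_d\|\le3\sqrt{1+\|\gamma\|},
$$

where $\gamma$ is the matrix in (6) for $\psi_d$. Since $\bar p_d\ge1/4$, concentration on the sphere gives

$$
\mathbb P\{y_d<1/2\}\le Ce^{-cd/(1+\|\gamma\|)} .
$$

By (6), $(1+\|\gamma\|)^2\le C(1+\langle x^2\rangle_d)$. Using $x\le r_d$, we get

$$
\mathbb P\{y_d<1/2\}^{1/2}\le C\,\frac{(1+\langle x^2\rangle_d)^2}{d^4}\le C\Delta_d .
$$

**Combination.** For every $y>0$,

$$
y^{-\sigma}\le1-\sigma(y-1)+C(y-1)^2+y^{-\sigma}\mathbf 1_{y<1/2}.
$$

Take expectations. Bound the last term by Cauchy–Schwarz and Lemma 9. ∎

### 6.3 Proof of Theorem 3

Let $u\ge1$. By Proposition 11, $Q_d^{-\sigma}\exp(-C\sum_{e>d}\Delta_e)$ is a nonnegative supermartingale as $d$ decreases. Apply the maximal inequality to it, and Markov's inequality to Proposition 10. With probability at least $1-N^Ce^{-u}$, we obtain

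$$
\sigma\log\frac1{Q_d}\le u+C\sum_{e>d}\Delta_e\quad(d\ge1),\qquad
Q_d^2\langle e^{\theta x^2/r_d}\rangle_d\le e^u\quad(d\ge2). \tag{14}
$$

Work on this event, and put $w_d=u+2\max_{e\ge d}\log(1/Q_e)\ge1$. The second bound in (14) gives $\langle e^{\theta x^2/r_d}\rangle_d\le e^{w_d}$. Hence $\langle x^2\rangle_d\le Cr_dw_d$ and $\langle x^4\rangle_d\le Cr_d^2w_d^2$. Together with $x\le r_d$, this gives

$$
\Delta_d\le Cw_d/N\quad(d>N),\qquad\Delta_d\le C\min\{1,w_d^2/d^2\}\quad(d\le N).
$$

The first bound in (14) gives $w_d\le Cu+C\sum_{e>d}\Delta_e$.

There are at most $\Lambda N$ steps with $d>N$. The discrete Gronwall inequality therefore gives $w_d\le Cu$ for $d\ge N$, and $\sum_{e>N}\Delta_e\le Cu$. So, for some constant $C_1$ and all $d\le N$,

$$
w_d\le C_1u+C_1\sum_{d<e\le N}\min\{1,w_e^2/e^2\}.
$$

Put $d_0=\lceil4C_1^2u\rceil$. Downward induction shows that $w_d\le2C_1u$ for $d_0\le d\le N$, because $\sum_{e>d}(2C_1u)^2/e^2\le u$ in that range. Each of the at most $d_0$ remaining terms of the sum is at most one. Thus $w_1\le Cu$.

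We have proved $\mathbb P\{Q<e^{-Cu}\}\le N^Ce^{-u}$ for every $u\ge1$, which is the theorem. ∎

## 7 Consequences for probability estimation

Stockmeyer reductions in the saturated regime estimate the probability of a uniformly random outcome to additive error $\eta/D_{M,N}$, where $\eta$ is inverse polynomial [6].

**Corollary 12 (Additive and relative accuracy).** *Let $\widetilde p$ be a possibly randomized estimate with $\mathbb P\{|\widetilde p-p_U(s)|>\eta/D_{M,N}\}\le\delta_0$, and let $\rho>0$.*

1. *In the setting of Theorem 3, the relative error exceeds $\rho$ with probability at most $\delta_0+N^C(\eta/\rho)^c$.*
2. *In the setting of Theorem 1, that probability is at most $\delta_0+\delta$ whenever $\eta/\rho$ is at most the threshold in that theorem.*
3. *In the setting of Theorem 2, the constant estimate $\widetilde p=0$ achieves $\eta=e^{-R'M}$ with $\delta_0=o(1)$.*

*Proof.* If the additive estimate succeeds and the relative error exceeds $\rho$, then $Q<\eta/\rho$. This gives the first two statements. The third restates Theorem 2. ∎

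For single photons, additive estimation at inverse polynomial accuracy thus yields relative estimation, with any inverse polynomial error and failure probability.

For GBS with a fixed fraction of vacuum inputs, the additive estimation problem for uniformly random outcomes is trivial. No hardness argument can be based on it. This does not provide a classical sampler, because Theorem 2 gives no efficient way to sample from $\mathcal T_U$.

## 8 The unresolved critical window

Theorems 1 and 2 place the threshold for saturated GBS at $K/M=1$. The same point appears in two separate calculations: the exponential factors in (5) cancel there, and the right side of (10) vanishes at $y=\nu$.

We have not proved a polynomial bound at $K=M$. Since Theorem 4 is sharp, such a bound must use more than holomorphy and a polynomial second moment. The restriction $\nu<1$ in Theorem 1 comes from the density in Lemma 6, and we do not know that it is necessary.

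The window $1\le M-K=o(M)$ is not covered. The best exponent $c$ in Theorem 3 is also open, as is a polynomial bound for $N\ll M\ll N^2$. Loss, threshold detection and average-case hardness need separate arguments.

## Appendix A: Proof of Lemma 6

For $M\ge2k$, the block $A$ has density proportional to $\det(1-AA^*)^p$ on the symmetric matrices with $\|A\|<1$, where $p=(M-2k-1)/2$ [23]. In our range $p\asymp M$. The case $k=1$ and unitary invariance give, for every fixed unit vector $x$,

$$
\mu\{|x^{\mathsf T}Ax|>t\}=(1-t^2)^{(M-1)/2}.
$$

**The norm under $\mu$.** Let $\tau>0$ be small. Take a $\sqrt\tau$-net of the unit sphere of $\mathbb C^k$ with at most $(9/\tau)^k$ points.

The real quadratic form $\|A\||x|^2-\operatorname{Re}x^{\mathsf T}Ax$ is nonnegative and has norm at most 2. By Takagi's factorization, it vanishes at some unit vector. So $\|A\|>1-2\tau$ implies $|x^{\mathsf T}Ax|>1-4\tau$ at some point of the net. For $\tau=\tau(\eta)$ small enough,

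$$
\mu\{\|A\|>1-2\tau\}\le(9/\tau)^k(8\tau)^{(M-1)/2}\le e^{-M}. \tag{15}
$$

**The replacement.** Choose a smooth even function $\varphi$ on $\mathbb R$ such that $2p\le\varphi''\le Cp$ and $\varphi(t)=-p\log(1-t^2)$ for $|t|\le1-\tau$. Put

$$
V(A)=\frac12\operatorname{tr}\varphi\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad\mu'\propto e^{-V},\qquad\mathcal B=\{\|A\|\le1-\tau\}.
$$

In an eigenbasis, the Hessian of a trace function multiplies matrix entries by divided differences of $\varphi'$. Hence $2pI\preceq\nabla^2V\preceq CpI$ in the Hilbert–Schmidt metric. By construction, $\mu$ and $\mu'$ have the same conditional law on $\mathcal B$.

**The norm under $\mu'$.** By Prékopa's theorem, $\ell(r)=\log\mu'\{\|A\|\le r\}$ is concave. By (15), $\ell(1-\tau)-\ell(1-2\tau)\le2e^{-M}$. Concavity then gives $\ell(M)-\ell(1-2\tau)=o(1)$.

The measure $\mu'$ is even and $2p$-strongly log-concave. So $\int\|A\|_{\rm HS}^2\,d\mu'\le CM$, and $\ell(M)=-o(1)$. It follows that the median of $\|A\|$ under $\mu'$ is at most $1-2\tau$.

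Gaussian concentration for strongly log-concave measures now gives

$$
\mu'\{\|A\|>1-2\tau+t\}\le2e^{-cMt^2}\qquad(t>0).
$$

This proves the two remaining estimates. ∎

## Appendix B: Proof of Lemma 9

We use the Carbery–Wright inequality [24]: a polynomial $P$ of degree at most $k$ in Gaussian variables satisfies $\mathbb P\{|P|\le\varepsilon\|P\|_2\}\le Ck\varepsilon^{1/k}$. Write $v=g/|g|$, with $g$ a standard complex Gaussian vector.

If $d=2$, then $|g|^4p$ is a polynomial of degree four with a fixed positive mean, and the lemma follows. Assume from now on that $d\ge3$.

**A bound with exponential loss.** We first show that, for $q\ge3$, $j\le k\le4q$ and every state on $\mathcal H_{q,k}$,

$$
\mathbb Ep^{-\sigma_1}\le C^q,\qquad\sigma_1=1/80 . \tag{16}
$$

By convexity, it suffices to treat a pure state $\psi$.

Put $b=\lfloor(q-1)/2\rfloor\ge q/4$. Choose integers $0\le k_1,\dots,k_b\le16$ with sum $k-j$. For an orthonormal basis $e_1,\dots,e_q$, let $\phi_0$ be the Fock state with $k_i$ photons in $e_{2i-1}$ and $j$ photons in $e_q$. The average of $|\langle\phi_0,\psi\rangle|^2$ over bases is $1/D_{q,k}\ge2^{-5q}$. Fix a basis that attains at least this value.

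In these coordinates, the vectors $w_i=\bar g_{2i}e_{2i-1}-\bar g_{2i-1}e_{2i}$ are orthogonal to each other and to $g$. Therefore

$$
\phi=a^\dagger(g)^j\prod_{i\le b}a^\dagger(w_i)^{k_i}|0\rangle
$$

has exactly $j$ photons in mode $v$. It follows that $p\ge|P|^2/\|\phi\|^2$, where $P=\langle\phi,\psi\rangle$.

As a function of $\bar g_q$, $P$ is a polynomial of degree at most $j$. Its coefficient of $\bar g_q^{\,j}$ is a polynomial in $g_1,\dots,g_{2b}$, of degree at most 16 in each variable. In that polynomial, the coefficient of $\prod_ig_{2i}^{k_i}$ has modulus at least $|\langle\phi_0,\psi\rangle|$.

By Carbery–Wright, a polynomial $P_1$ of degree at most 16 in one complex Gaussian variable satisfies $\mathbb E|P_1|^{-1/20}\le C|c_0|^{-1/20}$ for each of its coefficients $c_0$. Integrating one variable at a time gives $\mathbb E|P|^{-1/20}\le C^q$.

Also $\|\phi\|^2=|g|^{2j}\prod_ik_i!\,|w_i|^{2k_i}$, so $\mathbb E\|\phi\|^{1/20}\le C^q$. Cauchy–Schwarz proves (16).

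**Removing the dimension.** Let $3\le q\le d$. Generate $v$ by choosing a uniform $q$-dimensional subspace $E$ and then a uniform unit vector in $E$. Let $k$ be the number of photons in $E$, measured in the state $\psi$.

By Schur's lemma, after averaging over $E$, $k$ has the law of the sum of $q$ entries of a uniform pattern in $\mathcal S_{d,r}$. Since $r\le d$,

$$
\mathbb E\binom ki=\binom ri\frac{(q)_i}{(d)_i}\le\frac{(q)_i}{i!}.
$$

Hence $\mathbb E(3/2)^k\le2^q$ and $\mathbb P\{k>4q\}\le2^{-q}$. When $r=d$, we also have

$$
\mathbb P\{k=0\}=\prod_{i=1}^q\frac{d-i}{2d-i}\le2^{-q}.
$$

So, outside a set of subspaces $E$ of probability $2^{2-q}$, the reduced state on $E$ gives weight at least $1/2$ to the range $j\le k\le4q$. For the remaining $E$, Eq. (16) and convexity give $\mathbb E[p^{-\sigma_1}\mid E]\le2C^q$. Therefore

$$
\mathbb P\{p\le\varepsilon\}\le2^{2-q}+2C^q\varepsilon^{\sigma_1},
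$$

and the first term is absent when $q=d$.

Take $q=\min\{d,\max\{3,\lfloor c\log(1/\varepsilon)\rfloor\}\}$ with $c$ small. This gives $\mathbb P\{p\le\varepsilon\}\le C\varepsilon^{c'}$ with absolute constants, and the lemma holds for any $\sigma<c'/2$ that is also small enough for the case $d=2$. ∎
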